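\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\s}{\sigma}
\newcommand{\ve}{\varepsilon}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{Def}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Breakdown of Prandtl system]{Finite time breakdown of Prandtl system with non-uniform outflow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two dimensional Prandtl system with a steady, periodic and positive outflow $U$. We prove that, unless $U$ is constant, no solution which starts without back flow remains smooth for all time. The outflow may be arbitrarily close to a uniform stream, and the data need not be large, symmetric, monotone or analytic. For $U=1+\ve V$ with $V$ analytic and for monotone data, the life-span is at most a power of $\ve^{-1}$, whereas it is known to be almost exponentially long for small analytic perturbations under a uniform outflow. The proof rests on a zero number argument along inviscid particle paths and on a convex functional of the vorticity.
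\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the life-span of smooth solutions to the Prandtl system in $\R_+\times\Om$, where $\Om=\T\times\R_+$ and $\T=\R/2\pi\Z$:
\begin{equation}\label{P}
\left\{\begin{array}{l}
\p_tu+u\p_xu+v\p_yu-\p_{yy}u=F(x),\\
\p_xu+\p_yv=0,\\
u|_{y=0}=v|_{y=0}=0,\qquad \displaystyle\lim_{y\to\infty}u(t,x,y)=U(x),\\
u|_{t=0}=u_0.
\end{array}\right.
\end{equation}
Here $(u,v)$ is the velocity in the boundary layer, $U$ is a steady outflow, and $F=UU'=-\p_xp$ by Bernoulli's law. The pressure gradient is called favorable where $F\ge0$ and adverse where $F<0$. The system goes back to Prandtl \cite{Pra}; see \cite{OS} for the classical theory.

The term $v\p_yu$ costs one tangential derivative, and the linearized problem is in general ill-posed in Sobolev spaces \cite{GD}. Existence is known in two settings.

$\bullet$ For data which are monotone in $y$, local solutions were constructed in \cite{OS,AWXY,MW}. If the pressure gradient is favorable everywhere, there are global weak solutions \cite{XZ}; see \cite{JLY} for their regularity. A periodic outflow is favorable everywhere only if it is constant.

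$\bullet$ For data which are analytic or Gevrey in $x$, local solutions exist without monotonicity \cite{SC,LCS,KV,DG}. Zhang and Zhang \cite{ZZ} proved that the life-span exceeds $c\,\ve^{-4/3}$ when the analytic data and the outflow have size $\ve$. They took the outflow to be uniform, as a simplification, and asked whether their bound is sharp. Ignatova and Vicol \cite{IV} reached the time $\exp(\ve^{-1}/\log\ve^{-1})$ for $\ve$-perturbations of the error function profile, again with uniform outflow. The global statements of \cite{PZ,WWZ}, which involve a constraint on the vertical mean of the solution, also concern outflows independent of $x$.

\smallskip
In the opposite direction, E and Engquist \cite{EE} proved blow-up for $U=0$, and Kukavica, Vicol and Wang \cite{KVW} for $U=\kappa\sin x$. The singularity of \cite{EE} was described by Collot, Ghoul, Ibrahim and Masmoudi \cite{CGIM}. These works use large data, odd in $x$, for which $\p_xu$ solves a closed equation on the stagnation line $x=0$. No such reduction is available when $U>0$. In that case Wang and Zhu \cite{WZ} gave conditions under which the wall shear vanishes in finite time. For the steady equation this produces a singularity \cite{DM}. For the unsteady one it only marks the onset of back flow, and in the computations of van Dommelen and Shen \cite{vDS} the solution stays smooth well beyond it.

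This leaves open whether the long time theory extends to any non-uniform outflow, even to one as mild as $1+\ve\sin x$. We show that global smooth solutions do not exist for such outflows. We work in the following class.

\begin{Def}\label{def}
A solution of \eqref{P} on $[0,T)$ is \emph{regular} if, for all $0<t_0<t_1<T$:
\begin{itemize}
\item[(i)] $u$ and $\p_xu$ are bounded on $(0,t_1)\times\Om$, and $u(t)\to u_0$ locally uniformly in $\Om$ as $t\to0$;
\item[(ii)] for $2i+j+k\le3$, the function $(1+y)^2\p_t^i\p_x^j\p_y^k(u-U)$ is continuous and bounded on $[t_0,t_1]\times\overline\Om$.
\end{itemize}
\end{Def}

The bounds may depend on $t_0$ and $t_1$ in any way. The local solutions quoted above are regular when their data are smooth enough and decay fast enough in $y$. No compatibility condition is imposed, so the impulsive start $u_0=U$ (see \cite{CLS}) is allowed.

\begin{theorem}\label{th1}
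Let $U\in C^\infty(\T)$ be positive and non-constant. Assume that
\begin{equation}\label{sign}
u_0(x,y)\ge0\quad\text{whenever}\quad U'(x)\ge0.
\end{equation}
Then \eqref{P} has no regular solution on $[0,\infty)$.
\end{theorem}

For constant $U$, the heat equation provides global shear flows. Hence \emph{a positive periodic steady outflow admits a global regular solution with $u_0\ge0$ if and only if it is uniform}. Near a uniform stream the result can be made quantitative.

\begin{theorem}\label{th2}
Let $V$ be a non-constant real analytic function on $\T$, and let $M\ge1$. There exist $\ve_0,N>0$ with the following property. Let $U=1+\ve V$ with $0<\ve\le\ve_0$, and let $u$ be a regular solution on $[0,T)$ for which {\rm(ii)} also holds with $t_0=0$. If
\[
\p_yu_0>0\quad\text{and}\quad\|U-u_0\|_{L^1(\Om)}+\|\p_yu_0\|_{L^2(\Om)}\le M,
\]
then $T\le\ve^{-N}$.
\end{theorem}

\begin{rmk}
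Some comments on these statements are in order.
\begin{itemize}
\item[(1)] Theorem \ref{th1} applies to $U=1+\ve\sin x$ and $u_0=U(x)\operatorname{erf}(y/2)$ for every $0<\ve<1$. These data are analytic, monotone, and $O(\ve)$ close to the profile of \cite{IV}. We know of no earlier breakdown result for an outflow without stagnation point.

\item[(2)] If $u$ solves \eqref{P} with outflow $U$, then $\ve u(\ve t,x,\sqrt\ve\,y)$ solves it with outflow $\ve U$. Take $U$ analytic, positive and non-constant. The analytic solution with outflow $\ve U$ and datum $u_0=\ve U$ then has life-span $T_1/\ve$, and $T_1<\infty$ by Theorem \ref{th1}. So the bound $\ve^{-4/3}$ of \cite{ZZ} fails once the outflow is non-uniform.

\item[(3)] A smooth start from rest is covered as well. Let $u_0=0$ and let the outflow be $f(t)U(x)$, with $f(0)=0$, $f'\ge0$, and $f=1$ for $t\ge t_1$. Then $-\p_xp\ge0$ wherever $U'\ge0$, so the proof of Lemma \ref{lem:sign}(1) gives \eqref{sign} at time $t_1$. Both theorems also apply to three dimensional flows which do not depend on the second horizontal variable.

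\item[(4)] We argue by contradiction. The proof does not locate or describe the singularity, and the exponent $N$ is not sharp. We do not know whether \eqref{sign} can be removed.
\end{itemize}
\end{rmk}

The proof compares two estimates for the energy deficit
\begin{equation}\label{E}
E(t)=\frac12\int_\Om(U^2-u^2)\,dx\,dy.
\end{equation}
Smoothness enters through one observation: along the path of an inviscid particle, the difference between $u$ and the velocity of the particle solves a linear parabolic equation in $y$. It follows that back flow never reaches the favorable region, and that the profiles cannot fold more and more. In the favorable region the pressure keeps the wall layer thin, and this forces $E$ to grow at least linearly.

The retarded fluid must then be stored somewhere. It cannot form a thick slow layer in the adverse region, since the area of such a layer would grow exponentially. Anywhere else a large area requires small vorticity, and a convex functional of the vorticity shows that such fluid is produced at an arbitrarily small rate. The delicate places are the critical points of the pressure, where fluid can stay at rest. We treat them by a cut-off adapted to the pressure.

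Several ingredients have antecedents. Inviscid particle paths are central in \cite{vDS,HH}, and the restriction of \eqref{P} to a fixed vertical line is the starting point of \cite{EE,KVW}. The study of the shape of boundary layer profiles by the maximum principle is due to Nickel \cite{Ni58}. For monotone flows in Crocco variables, our convex functional is a smoothed Kruzhkov entropy for $1/\p_yu$, in the spirit of the $L^1$ estimates of \cite{XZ}.

Section \ref{s2} sets up the phase plane and two general lemmas. Section \ref{s3} contains the a priori estimates and the lower bound for $E$. Theorems \ref{th1} and \ref{th2} are proved in Sections \ref{s4} and \ref{s5}.

\medskip
We use the following notations. We write $\om=\p_yu$, $\tau=\om|_{y=0}$, $U_*=\min U$ and $a_\pm=\max(\pm a,0)$. The norm of $L^2(\Om)$ is $\|\cdot\|$, and $dx\,dy$ is omitted in integrals over $\Om$. In such integrals a function $\Phi(x,w)$, and each of its derivatives, is evaluated at $w=u(t,x,y)$. We fix a smooth nondecreasing function $\Lambda$ with $\Lambda=0$ on $(-\infty,0]$, $\Lambda(1/2)=1/2$ and $\Lambda=1$ on $[1,\infty)$. Positive constants $c,C$ may depend on $U$ and on the solution, but not on $t$ or on the parameters $\s,K,\eta$ introduced below.

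\section{Phase plane and functional framework}\label{s2}

By an \emph{orbit} we mean a solution of
\begin{equation}\label{orb}
\dot X=W,\qquad \dot W=F(X)
\end{equation}
in the phase plane $\T\times\R$, whose points are denoted by $(x,w)$. Set
\[
\cT=w\p_x+F(x)\p_w,\qquad H(x,w)=\tfrac12\bigl(w^2-U^2(x)\bigr).
\]
The flow of \eqref{orb} preserves area, and $\cT H=0$. We shall use the sets
\[
\cK=\{H\le-U_*^2/4\},\qquad \cP=\{w>0,\ -U_*^2/4<H<0\}.
\]
Outside $\cK$ one has $|w|>U_*/\sqrt2$, so both sets are invariant. The set $\cK$ is compact and contains the strip $|w|\le U_*/2$. The part of the phase plane occupied by the fluid at time $t$ is
\[
\Sigma_t=\{(x,u(t,x,y)):\ (x,y)\in\overline\Om\}.
\]

Let $X(t)$ be any $C^2$ curve and $W=\dot X$. By \eqref{P}, the function
\begin{equation}\label{g}
g(t,y)=u(t,X(t),y)-W(t)
\end{equation}
satisfies
\begin{equation}\label{geq}
\p_tg+v\p_yg+(\p_xu)g-\p_{yy}g=F(X)-\dot W,\qquad g(t,0)=-W(t),
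\end{equation}
where $v$ and $\p_xu$ are taken at $x=X(t)$. Along an orbit the right-hand side vanishes, and the following classical facts apply.

\begin{lem}\label{lem:sturm}
Let $g\in C^{1,2}([t_1,t_2]\times[0,L])$ solve $\p_tg=\p_{yy}g+b_1\p_yg+b_0g$, where $b_0,b_1,\p_tb_1,\p_yb_1$ are bounded.
\begin{itemize}
\item[(1)] {\rm(\cite{Ni62,Mat})} The number of sign changes of $g(t_2,\cdot)$ is at most the number of sign changes of $g$ along the parabolic boundary, run from $(t_2,0)$ through $(t_1,0)$ and $(t_1,L)$ to $(t_2,L)$.
\item[(2)] {\rm(\cite{Ang})} If $g$ does not vanish on the two lateral sides, then for all $t\in(t_1,t_2)$ outside a discrete set, $g(t,\cdot)$ has finitely many zeros, all of them simple.
\end{itemize}
\end{lem}

Write $D=\p_t+u\p_x+v\p_y$. A regular solution satisfies, for $t>0$,
\begin{equation}\label{vort}
Du=F+\p_y\om,\qquad D\om=\p_{yy}\om,\qquad \p_y\om|_{y=0}=-F.
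\end{equation}
Our integral estimates come from the next identity.

\begin{lem}\label{lem:id}
Let $\Phi(x,w)$ be locally Lipschitz, with $\p_w\Phi$ continuous, and let $\Phi$ vanish near the curve $w=U(x)$. Then
\begin{equation}\label{id0}
\frac d{dt}\int_\Om\Phi=\int_\Om\cT\Phi+\int_\Om\p_w\Phi\,\p_y\om.
\end{equation}
Suppose also that $\p_w^2\Phi$ is continuous. Let $G\in C^2(\R)$ and $\Gamma(r)=\int_0^r\bigl(G(\rho)-\rho G'(\rho)\bigr)d\rho$. Then
\begin{equation}\label{id}
\begin{split}
\frac d{dt}\int_\Om\Phi\,G(\om)={}&\int_\Om(\cT\Phi)\,G(\om)-\int_\Om\p_w^2\Phi\ \om\,\Gamma(\om)-\int_\Om\Phi\,G''(\om)(\p_y\om)^2\\
&+\int_\T\Bigl(\Phi(x,0)\,G'(\tau)F-\p_w\Phi(x,0)\,\Gamma(\tau)\Bigr)dx.
\end{split}
\end{equation}
\end{lem}

\begin{proof}
Locally uniformly in $t>0$, the function $\Phi(x,u)$ vanishes for large $y$. The field $(u,v)$ is divergence free and tangent to the wall, so $\frac d{dt}\int_\Om\Phi G(\om)=\int_\Om D(\Phi G(\om))$. By \eqref{vort},
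\[
D(\Phi G(\om))=(\cT\Phi)G(\om)+\p_w\Phi\,G(\om)\p_y\om+\Phi\,G'(\om)\p_{yy}\om.
\]
The choice $G=1$ gives \eqref{id0}. In general, integrate the last term by parts in $y$, using $\p_y\om|_{y=0}=-F$. The integral in $y$ of the last two terms becomes
\[
\Phi(x,0)G'(\tau)F-\int_0^\infty\Phi\,G''(\om)(\p_y\om)^2dy+\int_0^\infty\p_w\Phi\ \p_y\bigl(\Gamma(\om)\bigr)dy.
\]
One more integration by parts gives \eqref{id}.
\end{proof}

\section{A priori estimates and the growth of the energy deficit}\label{s3}

In this section and the next, $U$ and $u_0$ are as in Theorem \ref{th1}, and we suppose that $u$ is a regular solution on $[0,\infty)$. Since $\int_\T F\,dx=0$ and $F\not\equiv0$, the function $F$ takes both signs. After a translation we may assume $F(0)\ge0$. Put $t_*=2+9/U_*$.

\begin{lem}\label{lem:sign}
\begin{itemize}
\item[(1)] If $F(x)\ge0$, then $u(t,x,y)\ge0$ for all $t$ and $y$.
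\item[(2)] For $t\ge t_*$, every point of $\Sigma_t$ with $w\le U_*/2$ belongs to $\cK$.
\item[(3)] For $t\ge1$ one has $|u|\le C$.
\end{itemize}
\end{lem}

\begin{proof}
We first prove a comparison principle. Suppose that $W\le0$ and $\dot W\le F(X)$ on $[t_1,t_2]$, and that the function \eqref{g} is nonnegative at time $t_1\ge0$. On this interval $\p_xu=-\p_yv$ is bounded, and so is $v/y$. Moreover $g_-$ vanishes at $y=0$ and, for $t>0$, at large $y$. Multiplying \eqref{geq} by $-g_-(1+y)^{-2}$ and integrating by parts, we get
\[
\frac d{dt}\int_0^\infty\frac{g_-^2}{(1+y)^2}\,dy\le C(t_2)\int_0^\infty\frac{g_-^2}{(1+y)^2}\,dy.
\]
The integral tends to zero as $t\downarrow t_1$, by dominated convergence. Hence $g\ge0$ on $[t_1,t_2]$. The choice $X\equiv x$, $t_1=0$ gives (1).

For (2), it suffices to show that a point $(x,w)\notin\cK$ with $w<0$ does not lie in $\Sigma_t$. Choose $w'\in(w,0)$ with $(x,w')\notin\cK$, and take the orbit through $(x,w')$ at time $t$. It has $W<-U_*/\sqrt2$ at all times, so it crosses $x=0$ at some time $t_1\in[t-9/U_*,t]$. At that time $g\ge0$ by (1). The comparison principle gives $u(t,x,\cdot)\ge w'>w$.

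For (3), the function $H=H(x,u)$ satisfies
\begin{equation}\label{Heq}
DH-\p_{yy}H=-\om^2.
\end{equation}
It is negative at the wall and tends to zero as $y\to\infty$. By the maximum principle it is bounded above for $t\ge1$.
\end{proof}

\begin{lem}\label{lem:cross}
For $t\ge t_*$ and $0<\s\le U_*/2$,
\begin{equation}\label{cross}
\int_\Om\one_{\{|u|\le\s\}}|\om|\le C\s,\qquad \int_\Om\one_{\cP}(x,u)\,|\om|\le C.
\end{equation}
\end{lem}

\begin{proof}
Let $S(t,x,w)$ be the number of sign changes of $y\mapsto u(t,x,y)-w$. By Sard's theorem, for almost every $w$ all zeros of this function are simple. The area formula therefore gives, for every Borel set $A\subset\T\times\R$,
\begin{equation}\label{area}
\int_\Om\one_A(x,u)\,|\om|=\int_AS(t,x,w)\,dx\,dw.
\end{equation}

Take an orbit with $H<0$, and write $S(t)=S(t,X(t),W(t))$. The limit $U(X)-W$ of $g$ as $y\to\infty$ is bounded below by a positive constant. Thus, on a compact time interval in $(0,\infty)$, we have $g>0$ for $y\ge L$ with $L$ large. Lemma \ref{lem:sturm}(1) yields
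\begin{equation}\label{S1}
S(t_2)\le S(t_1)+\#\{t\in[t_1,t_2]:W(t)=0\},\qquad 0<t_1<t_2.
\end{equation}
On $\cP$ the velocity $W$ never vanishes, so $S$ is nonincreasing along orbits. Since the flow preserves area, $\int_\cP S\,dx\,dw$ is nonincreasing in $t$. At $t=1$ it is at most $\int_\Om|\om(1)|<\infty$. This proves the second bound.

Next we claim that, on every orbit with $H<0$,
\begin{equation}\label{S2}
S(t_2)\le S(t_1)+2.
\end{equation}
At an equilibrium, $S\equiv0$ by Lemma \ref{lem:sign}(1). On any other orbit the zeros of $W$ are simple, and $F(X)=\dot W$ has alternating signs at them. If no zero in $[t_1,t_2]$ has $F(X)>0$, there is at most one zero, and \eqref{S1} applies. Otherwise let $t'$ be the last such zero. Then $S(t')=0$ by Lemma \ref{lem:sign}(1), and $W$ has at most two zeros in $[t',t_2]$. So $S(t_2)\le2$, and \eqref{S2} follows.

Finally we show that every orbit in $\cK$ has a neighborhood of orbits on which $S(t_1)$ is bounded, for some $t_1\in(1,2)$. If the orbit is not an equilibrium, apply Lemma \ref{lem:sturm}(2) on a subinterval of $(1,2)$ where $W\ne0$. We obtain $t_1$ such that $g(t_1,\cdot)$ has finitely many zeros, all simple and none at the wall. Nearby orbits have the same number of zeros at time $t_1$.

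If the orbit is an equilibrium, then $g\ge0$, and $g$ is positive for large $y$. The strong maximum principle and Hopf's lemma give $g(t_1,y)>0$ for $y>0$ and $\p_yg(t_1,0)>0$, with $t_1=3/2$. Nearby orbits then have $S(t_1)\le1$.

By \eqref{S2} and the compactness of $\cK$, we conclude that $S(t,x,w)\le C$ for all $t\ge2$ and $(x,w)\in\cK$. The first bound now follows from \eqref{area}.
\end{proof}

\begin{lem}\label{lem:ens}
For $t\ge1$,
\begin{equation}\label{ens}
\|\om(t)\|^2+\int_1^t\|\p_y\om\|^2dt'\le C(1+t),\qquad \int_\Om\one_\cK(x,u)\le C(1+t)^2.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{vort},
\[
\frac12\frac d{dt}\|\om\|^2+\|\p_y\om\|^2=\int_\T F\tau\,dx.
\]
Since $\int_0^1\om\,dy=u|_{y=1}$ is bounded, $|\tau|\le C+\|\p_y\om\|_{L^2_y}$. So the right-hand side is at most $C+\frac12\|\p_y\om\|^2$, which proves the first bound.

For the second, take $G=1$ and $\Phi=\Lambda(-8H/U_*^2-1)$ in \eqref{id}. Here $\Phi\ge\one_\cK$, $\cT\Phi=0$ and $\p_w\Phi(x,0)=0$. Hence $\frac d{dt}\int_\Om\Phi\le C\|\om\|^2\le C(1+t)$.
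\end{proof}

\begin{prop}\label{prop:low}
There is $c>0$ such that $E(t)\ge ct-C$ for $t\ge1$.
\end{prop}

\begin{proof}
Integrating \eqref{Heq} over $\Om$ gives
\begin{equation}\label{Ep}
E'(t)=\|\om(t)\|^2.
\end{equation}
Choose an interval $I=[x_0,x_1]$ on which $F>0$. For $x\in I$ put
\[
a(x,w)=\bigl(U^2(x)-U^2(x_0)-w^2\bigr)_+,\qquad \Phi=(x_1-x)\,a^3,
\]
and extend $\Phi$ by zero. It vanishes at both ends of $I$ and is admissible in Lemma \ref{lem:id}. On $I$ we have $\cT\Phi=-wa^3$ and $\p_w\Phi(x,0)=0$. So \eqref{id} with $G=1$ gives
\begin{equation}\label{low1}
\frac d{dt}\int_\Om\Phi+\int_I\int_0^\infty ua^3\,dy\,dx\le C\|\om\|^2.
\end{equation}
For $x\in I$, the profile $u(t,x,\cdot)$ is nonnegative and runs from $0$ to $U(x)$. Therefore, with an absolute constant $c_0>0$,
\begin{align*}
c_0\bigl(U^2(x)-U^2(x_0)\bigr)^{9/4}&=\int_0^{U(x)}(wa^3)^{1/2}dw=\int_0^\infty(ua^3)^{1/2}\om\,dy\\
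&\le\int_0^\infty(ua^3+\om^2)\,dy.
\end{align*}
Integrate over $I$, and use \eqref{Ep}, \eqref{low1} and $\Phi\ge0$. We obtain
\begin{equation}\label{low2}
c_0(t-1)\int_I\bigl(U^2(x)-U^2(x_0)\bigr)^{9/4}dx\le C\bigl(E(t)-E(1)\bigr)+\int_\Om\Phi\Big|_{t=1},
\end{equation}
which is the assertion.
\end{proof}

\section{The proof of Theorem \ref{th1}}\label{s4}

We now bound $E$ from above. Fix $0<\s\le\min(1,U_*/2)$ and $K>0$.

Let $(a_j,b_j)$ be the connected components of $\{F<0\}$. Define
\[
d(x)=\min\Bigl(\int_{a_j}^xF_-\,dx',\ \int_x^{b_j}F_-\,dx'\Bigr)\quad\text{for }x\in(a_j,b_j),
\]
and $d=0$ on $\{F\ge0\}$. This is the distance to $\{F\ge0\}$ for the length element $F_-\,dx$. So $d$ is Lipschitz and $|d'|\le F_-$ almost everywhere. Set
\[
B(x)=\Bigl(\s-\frac{d(x)}{2\s}\Bigr)_+,\qquad s(x,w)=\frac{w+B(x)}\s.
\]
Then $0\le B\le\s$, $|B'|\le F_-/(2\s)$ and $\cT s=(F+wB')/\s$. Together with Lemma \ref{lem:sign}(1), this gives
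\begin{equation}\label{s}
\cT s\le-\frac{F_-}{2\s}\ \ \text{on }\{F<0,\ |w|\le\s\},\qquad s\ge1\ \ \text{on }\Sigma_t\cap\{F\ge0\}.
\end{equation}
Thus the cut-off $\Lambda(s)$ equals one at all equilibria of \eqref{orb}. On the adverse part of the wall it vanishes except where $d<2\s^2$. We measure this exceptional set by
\[
\varpi(\s)=\frac1\s\int_{\{d<2\s^2\}}F_-\,dx>0.
\]
Let $\ell_j=b_j-a_j$. Since $F(a_j)=0$, the interval $(a_j,b_j)$ contributes at most $\min(\|F'\|_{L^\infty}\ell_j^2,4\s^2)$ to the integral. As $\sum_j\ell_j\le2\pi$, dominated convergence gives
\begin{equation}\label{varpi}
\varpi(\s)\le C\sum_j\min(\ell_j,\s)\longrightarrow0\quad\text{as }\s\to0.
\end{equation}

We also need a cut-off at the outer edge of the layer. Fix a smooth concave nondecreasing function $k$ on $[0,\infty)$ with $k(0)=0$ and $k(r)=1$ for $r\ge U_*^2/4$. For $0<\eta\le U_*^2/12$, let $k_\eta$ be the convolution of $r\mapsto k((r-2\eta)_+)$ with a nonnegative mollifier supported in $[-\eta,\eta]$. Then $k_\eta=0$ for $r\le\eta$, $k_\eta=1$ for $r\ge U_*^2/2$, and
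\[
0\le k_\eta'\le C,\qquad k_\eta''\ge-C,\qquad k_\eta(r)\le k(r_+),\qquad \lim_{\eta\to0}k_\eta(r)=k(r_+).
\]
Our weight is
\[
\Phi(x,w)=\Lambda\bigl(s(x,w)\bigr)\,k_\eta\bigl(U^2(x)-w^2\bigr).
\]
If $s>0$ and $w\le\s$, then $|w|\le\s$ and the second factor equals one. Hence
\begin{equation}\label{split}
\Phi=\Lambda(s)\ \text{ for }w\le\s,\qquad \Phi=k_\eta(U^2-w^2)\ \text{ for }w\ge\s.
\end{equation}

The function of the vorticity is $G(r)=\log(1+e^{-Kr})$. One computes
\[
G(r)-rG'(r)=\log(1+e^{-Kr})+\frac{Kr}{1+e^{Kr}},
\]
which is an even, positive and integrable function of $Kr$. Therefore
\begin{equation}\label{G}
\begin{gathered}
G>0,\qquad -K<G'<0,\qquad G''>0,\qquad G(r)\ge\log2-\tfrac12Kr,\\
r\Gamma(r)\ge0,\qquad |\Gamma|\le C/K.
\end{gathered}
\end{equation}
The last bound holds for both signs of $r$. This is what allows us to treat back flow and non-monotone profiles.

Let $\cN(t)=\int_\Om\Phi\,G(\om)$. In \eqref{id} the term containing $G''$ is nonpositive. We treat the other terms for $t\ge t_*$.

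\medskip
\noindent$\bullet$ \underline{Estimate of $\int_\Om(\cT\Phi)G(\om)$}

\smallskip
Since $\cT H=0$, we have $\cT\Phi=k_\eta\,\Lambda'(s)\,\cT s$. Where $\Lambda'(s)\ne0$ one has $0<s<1$, so $|w|\le\s$. On $\Sigma_t$ this also forces $F<0$, by \eqref{s}. Hence $\cT\Phi\le0$ on $\Sigma_t$, and
\begin{equation}\label{I1}
\int_\Om(\cT\Phi)\,G(\om)\le0.
\end{equation}

\medskip
\noindent$\bullet$ \underline{Estimate of $-\int_\Om\p_w^2\Phi\ \om\,\Gamma(\om)$}

\smallskip
For $w\ge\s$ we have $\p_w^2\Phi=4w^2k_\eta''-2k_\eta'$, and this vanishes outside $\cP$. By \eqref{split},
\[
\p_w^2\Phi\ge-C\s^{-2}\one_{\{|w|\le\s\}}-C\one_\cP.
\]
Since $0\le\om\Gamma(\om)\le C|\om|/K$, Lemma \ref{lem:cross} gives
\begin{equation}\label{I2}
-\int_\Om\p_w^2\Phi\ \om\,\Gamma(\om)\le\frac C{K\s}.
\end{equation}

\medskip
\noindent$\bullet$ \underline{Estimate of the wall terms}

\smallskip
We have $|\p_w\Phi(x,0)|\le C/\s$ and $G'(\tau)F\le KF_-$. Also $\Phi(x,0)=\Lambda(B/\s)$ lies in $[0,1]$ and vanishes where $d\ge2\s^2$. Thus
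\begin{equation}\label{I3}
\int_\T\Bigl(\Phi(x,0)G'(\tau)F-\p_w\Phi(x,0)\Gamma(\tau)\Bigr)dx\le K\s\varpi(\s)+\frac C{K\s}.
\end{equation}

\medskip
The functional $\cN$ gives no control of the slow and reversed fluid in the adverse region. We denote its area by
\[
m_\s(t)=\bigl|\{(x,y)\in\Om:\ s(x,u(t,x,y))\le1/2\}\bigr|.
\]
It is estimated in Lemma \ref{lem:slow} below, and we first show how the theorem follows.

\begin{proof}[Proof of Theorem \ref{th1}]
By \eqref{id} and \eqref{I1}--\eqref{I3}, for $t\ge t_*$,
\[
\cN(t)\le\cN_0+C\Bigl(\frac1{K\s}+K\s\varpi(\s)\Bigr)t,\qquad
\cN_0=\int_\Om k\bigl((U^2-u^2)_+\bigr)G(\om)\Big|_{t=t_*}.
\]
The number $\cN_0$ is finite and independent of $\eta$. By \eqref{G},
\[
\log2\int_\Om\Phi\le\cN(t)+\frac K2\int_\Om\Phi\,\om
=\cN(t)+\frac K2\int_\T\int_0^{U(x)}\Phi(x,w)\,dw\,dx\le\cN(t)+CK.
\]
Since $k$ is concave and $\Lambda(s)\ge1/2$ for $s\ge1/2$, we also have
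\[
U^2-u^2\le Ck\bigl((U^2-u^2)_+\bigr)\le2C\Lambda(s)\,k\bigl((U^2-u^2)_+\bigr)+C\one_{\{s\le1/2\}}.
\]
We let $\eta\to0$ and apply Fatou's lemma. This gives
\begin{equation}\label{up}
E(t)\le C\Bigl(\frac1{K\s}+K\s\varpi(\s)\Bigr)t+C(\cN_0+K)+Cm_\s(t).
\end{equation}
Choose $K=\s^{-1}\varpi(\s)^{-1/2}$. Proposition \ref{prop:low} and Lemma \ref{lem:slow} then imply
\[
0<c\le\liminf_{t\to\infty}\frac{E(t)}t\le C\sqrt{\varpi(\s)},
\]
with $c$ and $C$ independent of $\s$. For small $\s$ this contradicts \eqref{varpi}. So no global regular solution exists.
\end{proof}

We turn to the estimate that was postponed.

\begin{lem}\label{lem:slow}
For each fixed $\s$, one has $\liminf_{t\to\infty}m_\s(t)<\infty$.
\end{lem}

\begin{proof}
The set $\{d\ge\s^2/4\}$ is a compact subset of $\{F<0\}$. So there is $f_\s\in(0,1]$ such that $F_-\ge f_\s$ on it. For $x\in[0,2\pi)$ put
\[
\psi_1=\bigl(\tfrac34-s\bigr)_+,\qquad \psi_2=\bigl(-w-\tfrac\s{16}\bigr)_+,\qquad \Psi=\psi_1^2+Ae^{-x}\psi_2^2,
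\]
where $A\ge1$ is chosen below. By Lemma \ref{lem:sign}(1) and \eqref{s}, both $\psi_1$ and $\psi_2$ vanish on $\Sigma_t\cap\{F\ge0\}$. Since $F(0)\ge0$, the function $\psi_2(x,u)$ vanishes near the line $x=0$, locally uniformly in time. So the jump of $e^{-x}$ on that line is harmless, and \eqref{id0} applies to $\Psi$.

We estimate $\cT\Psi$ on $\Sigma_t\cap\{F<0\}$ for $t\ge t_*$. First,
\begin{equation}\label{T2}
\cT(e^{-x}\psi_2^2)=e^{-x}\bigl(-w\psi_2^2+2F_-\psi_2\bigr)\ge\frac{e^{-2\pi}\s}{16}\,\psi_2^2.
\end{equation}
Next suppose that $\psi_1>0$, that is, $w+B<3\s/4$. There are two cases.

If $w\ge-\s/8$, then $|w|\le\s$, $\psi_1\le1$ and $B<7\s/8$. The last inequality means $d>\s^2/4$. By \eqref{s},
\[
\cT(\psi_1^2)=-2\psi_1\cT s\ge\s^{-1}f_\s\psi_1\ge f_\s\psi_1^2.
\]
If $w<-\s/8$, then $\psi_2\ge\s/16$. Since $|w|\le C$ on $\Sigma_t$, we have $\psi_1\le C/\s$ and $|\cT s|\le C/\s^2$. Therefore
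\[
\psi_1^2+|\cT(\psi_1^2)|\le C\s^{-3}\le C\s^{-5}\psi_2^2.
\]

Take $A=C_1\s^{-6}$ with $C_1$ large. In view of \eqref{T2}, we obtain on $\Sigma_t$
\[
\cT\Psi\ge f_\s(\psi_1^2+\psi_2^2),\qquad \Psi\le A(\psi_1^2+\psi_2^2),\qquad (\p_w\Psi)^2\le CA^2(\psi_1^2+\psi_2^2).
\]
Let $R(t)=\int_\Om\Psi$. By \eqref{id0} and Young's inequality,
\begin{equation}\label{R}
R'\ge\gamma R-C_\s\|\p_y\om\|^2,\qquad \gamma=\frac{f_\s}{2A},\qquad C_\s=\frac{CA^2}{f_\s}.
\end{equation}
On the support of $\Psi$ one has $w\le\s$. Lemma \ref{lem:sign}(2) and \eqref{ens} therefore show that $R$ grows at most polynomially:
\begin{equation}\label{R2}
\tfrac1{16}m_\s(t)\le R(t)\le CA(1+t)^2.
\end{equation}
Integrating \eqref{R} from $t$ to $T$ gives
\begin{equation}\label{R3}
R(t)\le e^{-\gamma(T-t)}R(T)+C_\s\int_t^Te^{-\gamma(t'-t)}\|\p_y\om(t')\|^2dt'.
\end{equation}
By \eqref{R2}, the first term disappears as $T\to\infty$. We then integrate in $t$ and use \eqref{ens}:
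\begin{align*}
\int_{t_*}^{t_1}R\,dt&\le\frac{C_\s}\gamma\Bigl(\int_{t_*}^{t_1}\|\p_y\om\|^2dt'+\int_{t_1}^\infty e^{-\gamma(t'-t_1)}\|\p_y\om\|^2dt'\Bigr)\\
&\le\frac{CC_\s}\gamma\Bigl(1+t_1+\frac1\gamma\Bigr).
\end{align*}
So the time averages of $R$ stay bounded as $t_1\to\infty$, and the lemma follows from \eqref{R2}.
\end{proof}

\section{The proof of Theorem \ref{th2}}\label{s5}

Decreasing $T$ slightly, we may assume that $T<\infty$ and that (ii) holds on $[0,T]$. We repeat the preceding estimates on this interval, with the initial time $0$ in place of $1$ and $t_*$. Take $\ve_0$ so small that $1/2\le U\le2$. In this section, constants and exponents depend only on $V$ and $M$.

\medskip
\noindent$\bullet$ \underline{The a priori estimates}

\smallskip
Since $0\le u_0\le U$, equation \eqref{Heq} gives $|u|\le U$. Every orbit with $W<0$ at all times has $g(0,\cdot)\ge0$, so Lemma \ref{lem:sign}(2) holds for all $t\ge0$. Since $u_0$ is monotone, $S\le1$ at time $0$, and \eqref{S2} gives $S\le3$ on $\{H<0\}$. Hence \eqref{cross} holds on $[0,T]$ with a uniform constant. The same is true of \eqref{ens}, because the initial values of the two functionals in its proof are bounded in terms of $M$.

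\medskip
\noindent$\bullet$ \underline{The two bounds for $E$}

\smallskip
In Proposition \ref{prop:low}, take a fixed interval $I$ on which $V'>0$. Since $E(0)\ge0$, inequality \eqref{low2} gives
\[
E(t)\ge c\,\ve^{9/4}t-C.
\]
The set $\{V'<0\}$ has finitely many components, so $\varpi(\s)\le C\s$. Also $\cN_0\le C$, because $G(\om)\le\log2$ at time $0$. We take $\s=\ve^5$ and $K=\s^{-3/2}$ in \eqref{up}, and find
\[
E(t)\le C\ve^{5/2}t+C\ve^{-15/2}+CR(t).
\]
For $\ve_0$ small, the two bounds imply
\begin{equation}\label{q}
\ve^{9/4}t\le C\ve^{-15/2}+CR(t)\qquad\text{for }0\le t\le T.
\end{equation}

\medskip
\noindent$\bullet$ \underline{Estimate of $\int_0^{T/2}R\,dt$}

\smallskip
A point with $d\ge\s^2/4$ lies at distance at least $c\s^2$ from the zeros of $V'$. These zeros have finite order, at most $n$ say. So we can take $f_\s=c\,\ve\s^{2n}$. Then $A$, $\gamma^{-1}$ and $C_\s$ in \eqref{R} are bounded by fixed powers of $\ve^{-1}$.

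Integrate \eqref{R3} over $[0,T/2]$, and use \eqref{R2} and \eqref{ens}. Since $(1+T)e^{-\gamma T/2}\le C/\gamma$, we get for some $n_1$
\[
\int_0^{T/2}R\,dt\le\frac{CA}\gamma e^{-\gamma T/2}(1+T)^2+\frac{CC_\s}\gamma(1+T)\le\ve^{-n_1}(1+T).
\]

\medskip
Integrating \eqref{q} over $[0,T/2]$ now yields
\[
\ve^{9/4}T^2\le C\bigl(\ve^{-15/2}+\ve^{-n_1}\bigr)(1+T).
\]
Hence $T\le\ve^{-N}$ for some $N$ depending only on $V$ and $M$. This proves Theorem \ref{th2}. \qed

\begin{thebibliography}{99}

\bibitem{AWXY} R. Alexandre, Y.-G. Wang, C.-J. Xu and T. Yang, Well-posedness of the Prandtl equation in Sobolev spaces, {\it J. Amer. Math. Soc.} {\bf 28} (2015), 745--784.

\bibitem{Ang} S. Angenent, The zero set of a solution of a parabolic equation, {\it J. Reine Angew. Math.} {\bf 390} (1988), 79--96.

\bibitem{CLS} M. Cannone, M. C. Lombardo and M. Sammartino, Well-posedness of Prandtl equations with non-compatible data, {\it Nonlinearity} {\bf 26} (2013), 3077--3100.

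\bibitem{CGIM} C. Collot, T.-E. Ghoul, S. Ibrahim and N. Masmoudi, On singularity formation for the two dimensional unsteady Prandtl system around the axis, arXiv:1808.05967.

\bibitem{DM} A.-L. Dalibard and N. Masmoudi, Separation for the stationary Prandtl equation, {\it Publ. Math. Inst. Hautes \'Etudes Sci.} {\bf 130} (2019), 187--297.

\bibitem{DG} H. Dietert and D. G\'erard-Varet, Well-posedness of the Prandtl equations without any structural assumption, {\it Ann. PDE} {\bf 5} (2019), Paper No. 8.

\bibitem{EE} W. E and B. Engquist, Blowup of solutions of the unsteady Prandtl's equation, {\it Comm. Pure Appl. Math.} {\bf 50} (1997), 1287--1293.

\bibitem{GD} D. G\'erard-Varet and E. Dormy, On the ill-posedness of the Prandtl equation, {\it J. Amer. Math. Soc.} {\bf 23} (2010), 591--609.

\bibitem{HH} L. Hong and J. K. Hunter, Singularity formation and instability in the unsteady inviscid and viscous Prandtl equations, {\it Commun. Math. Sci.} {\bf 1} (2003), 293--316.

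\bibitem{IV} M. Ignatova and V. Vicol, Almost global existence for the Prandtl boundary layer equations, {\it Arch. Ration. Mech. Anal.} {\bf 220} (2016), 809--848.

\bibitem{JLY} H. Jia, Z. Lei and C. Yuan, Global well-posedness and regularity of the dynamical Prandtl equation, arXiv:2606.13134.

\bibitem{KV} I. Kukavica and V. Vicol, On the local existence of analytic solutions to the Prandtl boundary layer equations, {\it Commun. Math. Sci.} {\bf 11} (2013), 269--292.

\bibitem{KVW} I. Kukavica, V. Vicol and F. Wang, The van Dommelen and Shen singularity in the Prandtl equations, {\it Adv. Math.} {\bf 307} (2017), 288--311.

\bibitem{LCS} M. C. Lombardo, M. Cannone and M. Sammartino, Well-posedness of the boundary layer equations, {\it SIAM J. Math. Anal.} {\bf 35} (2003), 987--1004.

\bibitem{MW} N. Masmoudi and T. K. Wong, Local-in-time existence and uniqueness of solutions to the Prandtl equations by energy methods, {\it Comm. Pure Appl. Math.} {\bf 68} (2015), 1683--1741.

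\bibitem{Mat} H. Matano, Nonincrease of the lap-number of a solution for a one-dimensional semilinear parabolic equation, {\it J. Fac. Sci. Univ. Tokyo Sect. IA Math.} {\bf 29} (1982), 401--441.

\bibitem{Ni58} K. Nickel, Einige Eigenschaften von L\"osungen der Prandtlschen Grenzschicht-Differentialgleichungen, {\it Arch. Ration. Mech. Anal.} {\bf 2} (1958), 1--31.

\bibitem{Ni62} K. Nickel, Gestaltaussagen \"uber L\"osungen parabolischer Differentialgleichungen, {\it J. Reine Angew. Math.} {\bf 211} (1962), 78--94.

\bibitem{OS} O. A. Oleinik and V. N. Samokhin, {\it Mathematical Models in Boundary Layer Theory}, Chapman \& Hall/CRC, 1999.

\bibitem{PZ} M. Paicu and P. Zhang, Global existence and decay of solutions to Prandtl system with small analytic data, arXiv:1911.03690.

\bibitem{Pra} L. Prandtl, \"Uber Fl\"ussigkeitsbewegung bei sehr kleiner Reibung, {\it Verh. III. Internat. Math.-Kongr., Heidelberg} (1904), 484--491.

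\bibitem{SC} M. Sammartino and R. E. Caflisch, Zero viscosity limit for analytic solutions of the Navier--Stokes equation on a half-space. I, {\it Comm. Math. Phys.} {\bf 192} (1998), 433--461.

\bibitem{vDS} L. L. van Dommelen and S. F. Shen, The spontaneous generation of the singularity in a separating laminar boundary layer, {\it J. Comput. Phys.} {\bf 38} (1980), 125--140.

\bibitem{WWZ} C. Wang, Y. Wang and P. Zhang, On the global small solution of 2-D Prandtl system with initial data in the optimal Gevrey class, arXiv:2103.00681.

\bibitem{WZ} Y.-G. Wang and S.-Y. Zhu, Separation of the two-dimensional unsteady Prandtl boundary layers under an adverse pressure gradient, arXiv:1801.10481.

\bibitem{XZ} Z. Xin and L. Zhang, On the global existence of solutions to the Prandtl's system, {\it Adv. Math.} {\bf 181} (2004), 88--133.

\bibitem{ZZ} P. Zhang and Z. Zhang, Long time well-posedness of Prandtl system with small and analytic initial data, {\it J. Funct. Anal.} {\bf 270} (2016), 2591--2615.

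\end{thebibliography}
\end{document}
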